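\documentclass{amsart}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eo}{\eta^{\mathrm o}}
\newcommand{\es}{\eta^{\mathrm s}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}

\title[Blowup for the defocusing real-valued wave equation]{Blowup for the defocusing real-valued nonlinear wave equation in the range $s_c>3/2$}
\author{Claude}
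\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove finite time blowup from smooth, compactly supported, radial, real-valued data for $\pa_{tt}w=\Delta w-w^p$ in $\R^{d+1}$, for all odd $p\ge7$ if $d=4$, all odd $p\ge5$ if $d=5$, and all odd $p\ge3$ if $d\ge6$. This is the whole range allowed by radial self-similar front compression. It contains every supercritical pair with $d\ge4$ and $p$ odd, except $(d,p)=(4,5)$ and $(5,3)$.

The proof has two parts and uses no computer assistance. A complex-analytic argument gives infinitely many smooth imploding profiles for the relativistic Euler equations, in every dimension $d\ge2$ and for every sound speed in $(0,1)$. The oscillating wave built on such a profile is then corrected to an exact solution by solving the equation outward from the axis of symmetry. In that direction its parametric instability is absent.
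\end{abstract}

\maketitle

\section{Introduction}

This paper concerns singularity formation for the defocusing wave equation
\begin{equation}\label{eq:wave}
\pa_{tt}w=\Delta w-w^p,\qquad w(t,x)\in\R,\quad x\in\R^d,
\end{equation}
where $p\ge3$ is odd. Smooth compactly supported data launch a unique smooth solution, which continues for as long as it stays bounded \cite{So}. The energy
\[
\int_{\R^d}\tfrac12\big(|\pa_tw|^2+|\nabla w|^2\big)+\tfrac1{p+1}w^{p+1}\,dx
\]
is conserved, and the scaling of the equation preserves the $\dot H^{s_c}$ norm, where
\[
s_c=\frac d2-\frac2{p-1}.
\]
If $s_c\le1$, smooth solutions are global \cite{Jo,St,Gr,SS}. The equation is called supercritical if $s_c>1$.

Tao \cite{Tao} obtained supercritical blowup for defocusing systems with a specially designed potential. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1} obtained it for the defocusing Schr\"odinger equation by front compression, a mechanism driven by an imploding fluid. Shao, Wei and Zhang \cite{SWZ1,SWZ2} found the relativistic version of this mechanism. They proved blowup for the \emph{complex-valued} wave equation for odd $p\ge29$ if $d=4$ and odd $p\ge17$ if $d\ge5$. Buckmaster and Chen \cite{BC} added the case $(d,p)=(4,7)$ with a computer-assisted proof.

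Real-valued blowup was found very recently. Cadiot, Ionescu and Palasek \cite{CIP} used computer assistance to construct discretely self-similar solutions, which give blowup for $p=3$, $d\ge9$, for $p=5$, $d\ge7$, and for $p=7$, $d\ge6$. Shao, Wei and Zhang \cite{SWZ3} used front compression to treat $d\ge4$ and all sufficiently large odd $p$.

\subsection{Self-similar ansatz}
We write $\Box=-\pa_{tt}+\Delta$ and $\pa f\cdot\pa g=-f_tg_t+\nabla f\cdot\nabla g$, and $\pa\,\cdot$ denotes the corresponding divergence. Let $Q$ be the even solution of
\[
Q''+Q^p=0,\qquad Q(0)>0,
\]
with minimal period $2\pi$. It satisfies $Q(\theta+\pi)=-Q(\theta)$. Following Whitham \cite{Wh} and \cite{SWZ3}, we look for $w\approx\rho\,Q(\phi)$. A computation gives
\[
\Box(\rho Q)-(\rho Q)^p=-\rho Q^p\,(\rho^{p-1}+\pa\phi\cdot\pa\phi)+\rho^{-1}Q'\,\pa\cdot(\rho^2\pa\phi)+Q\,\Box\rho .
\]
The last term is of lower order when the phase is large. The other two vanish if
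\begin{equation}\label{eq:euler}
\rho^{p-1}=-\pa\phi\cdot\pa\phi,\qquad \pa\cdot(\rho^2\pa\phi)=0 .
\end{equation}
These are the irrotational relativistic Euler equations with sound speed $\ell^{-1/2}$, where $\ell=1+\frac4{p-1}$.

Let $s=T-t$, $r=|x|$, $Z=r/s$ and $k=d-1$. For $\beta>1$ we put $b=\beta-1$ and consider
\begin{equation}\label{eq:ansatz}
\phi_0=s^{-b}\hat\phi(Z),\qquad \rho_0=s^{-\frac{2\beta}{p-1}}\hat\rho(Z),
\end{equation}
where
\begin{equation}\label{eq:hat}
\hat\phi=\frac1b\exp\Big(b\int_0^Z\frac{V(Z')\,dZ'}{1-Z'V(Z')}\Big),\qquad
\hat\rho=\Big(b\,\hat\phi\,\frac{\sqrt{1-V^2}}{1-ZV}\Big)^{\frac2{p-1}} .
\end{equation}
Then $V=\pa_r\phi_0/\pa_t\phi_0$, and $(\rho_0,\phi_0)$ solves \eqref{eq:euler} if $V$ solves
\begin{equation}\label{eq:ODE}
Z\big((1-ZV)^2-\ell(Z-V)^2\big)\frac{dV}{dZ}=(1-V^2)\big(\beta\ell(1-V^2)Z-kV(1-ZV)\big);
\end{equation}
see \cite[Section 2.1]{SWZ2}. By \cite[Lemma 2.1]{SWZ1}, a $C^1$ solution $V:[0,1]\to(-1,1)$ with $V(0)=0$ and $\beta>0$ can exist only if
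\[
\beta<\beta_*:=\frac{d-1}{\ell+\sqrt\ell}.
\]
The phase $\phi_0$ blows up because $\beta>1$. The mechanism therefore requires
\begin{equation}\label{eq:range}
\ell+\sqrt\ell<d-1 .
\end{equation}
For odd $p$, condition \eqref{eq:range} is equivalent to $s_c>3/2$, and to
\begin{equation}\label{eq:list}
d=4,\ p\ge7,\qquad\text{or}\qquad d=5,\ p\ge5,\qquad\text{or}\qquad d\ge6,\ p\ge3 .
\end{equation}

\subsection{Main results}
We show that \eqref{eq:range} is also sufficient, even for real-valued solutions. The first result provides the profiles.

\begin{thm}\label{thm:profile}
Let $d\ge2$ be an integer and let $\ell>1$ be real. There is a sequence $\beta_j\uparrow\beta_*$ such that, for $\beta=\beta_j$, equation \eqref{eq:ODE} has an odd real-analytic solution $V:\R\to(-1,1)$ with $V(Z)<Z$ for all $Z>0$.
\end{thm}

Under \eqref{eq:range} we have $\beta_j>1$ for large $j$. Each of these profiles governs a singularity of \eqref{eq:wave}.

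\begin{thm}\label{thm:main}
Let $p$ be odd and let $(d,p)$ satisfy \eqref{eq:list}. Let $(\beta,V)$ be given by Theorem \ref{thm:profile} with $\beta>1$. Then there are $T>0$ and radial real-valued data $(w_0,w_1)\in C_c^\infty(\R^d)^2$ with the following properties. The solution of \eqref{eq:wave} is smooth on $[0,T)\times\R^d$, it is bounded outside every neighborhood of $x=0$, and
\begin{equation}\label{eq:asym}
\lim_{t\uparrow T}\ \sup_{|x|\le T-t}\Big|(T-t)^{\frac{2\beta}{p-1}}w(t,x)-\hat\rho(Z)\,Q\big((T-t)^{1-\beta}\hat\phi(Z)\big)\Big|=0 .
\end{equation}
In particular $\|w(t)\|_{L^\infty}\gtrsim(T-t)^{-\frac{2\beta}{p-1}}$ for $t$ close to $T$.
\end{thm}

\begin{remark}
The range \eqref{eq:list} contains all the pairs treated in \cite{SWZ2,BC,CIP,SWZ3}. A real solution also solves the complex-valued equation, so Theorem \ref{thm:main} gives the blowup result of \cite{BC} and its extension to all of \eqref{eq:range}, which was suggested there. To our knowledge, pairs such as $(4,9)$, $(5,5)$, $(6,5)$, $(6,3)$, $(7,3)$ and $(8,3)$ are new even for complex-valued solutions.
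\end{remark}

\begin{remark}
One would like to prove blowup whenever $s_c>1$, and we do not achieve this. For odd $p$, the cases left open are $d=3$ with $p\ge7$, and $(d,p)=(4,5),(5,3)$. In these cases $\beta_*<1$, so no profile of the form \eqref{eq:ansatz} is available and another mechanism is needed.
\end{remark}

\subsection{Comparison with earlier methods}
The profiles in \cite{MRRS2,BCG,SWZ1,BC} are found by shooting. The shooting argument requires the sign of certain Taylor coefficients at the sonic point. This sign has to be checked for the parameters at hand, which restricts the range or calls for a computer. We work near $\beta=\beta_*$, as in \cite{BC}, but we never determine this sign. We continue the solution around the sonic point in the complex plane and show that a certain complex number winds around the origin infinitely often as $\beta\uparrow\beta_*$. The one degenerate case is excluded by analytic continuation in $\beta$ to an explicitly solvable problem. The complex time and the sectorial solution of Section \ref{sec:sonic} are standard tools in the theory of saddle-node unfoldings \cite{RT,Ro}. See also \cite{KS} for the relation between that theory and \cite{MRRS2}.

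For real solutions, the linearized equation contains the periodic potential $pQ^{p-1}$, which causes parametric resonance. The resulting growth is exponential in the phase, so the backward-in-time construction of \cite{SWZ2} does not apply. In \cite{SWZ3} the growth is offset by a gain of analyticity, under a quantitative condition on the profile that is verified for large $p$. We instead use the radial variable as the evolution variable, in the spirit of spatial dynamics \cite{Ki}. This loses only powers of the phase and imposes no condition on the profile.

We take from \cite{SWZ2} the idea of summing a formal expansion to all orders. We also take from it the solvability of the linearized Euler equations, stated in Proposition \ref{prop:SWZ}. The form of the expansion goes back to Luke \cite{Lu}.

\subsection{Related results}
Smooth implosions for the non-relativistic Euler equations were constructed in \cite{MRRS2,BCG}. For the relativistic equations, \cite{SWZ1} gives one profile for every $\ell>1$ if $d=2,3$, and for $\ell$ close to $1$ if $d\ge4$. The paper \cite{BC} gives infinitely many profiles for $(d,\ell)=(4,5/3)$. Blowup for the defocusing Schr\"odinger equation in dimensions three, four and five was obtained in \cite{BCGS}, using self-similar profiles of the full equation.

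\section{The ODE for the self-similar profile}\label{sec:ODE}

In Sections \ref{sec:ODE} and \ref{sec:sonic}, $d\ge2$ and $\ell>1$ are arbitrary, $c=\ell^{-1/2}$, and $b=\beta-1$ may have either sign.

\subsection{Relative velocity and the sonic point}
For $0<Z<1$ and $|V|<1$ set
\[
v=\frac{Z-V}{1-ZV},\qquad z=\frac1Z-1 .
\]
The origin corresponds to $z=\infty$ and the light cone to $z=0$. We have
\[
\frac{v_Z}{1-v^2}=\frac1{1-Z^2}-\frac{V_Z}{1-V^2},\qquad
\frac{1-V^2}{(1-ZV)^2}=\frac{1-v^2}{1-Z^2},\qquad \frac V{1-ZV}=\frac{Z-v}{1-Z^2}.
\]
These identities turn \eqref{eq:ODE} into
\begin{equation}\label{eq:v}
z(2+z)(1-\ell v^2)\frac{dv}{dz}=(1-v^2)\big(kzv-P(v)\big),\qquad P(v)=\ell b\,v^2-kv+d-\beta\ell .
\end{equation}
Note that
\[
P(0)=d-\beta\ell,\qquad P(1)=1-\ell<0,\qquad P(c)=kc\,\delta,\quad\text{where }\delta:=\frac{\ell-1}{kc}(\beta_*-\beta).
\]
The sonic point is $(z,v)=(\delta,c)$. For $0<\beta\le d/\ell$, the polynomial $P$ has exactly one zero $v_P$ in $[0,1)$, and $P'(v_P)<0$. The difference $v_P-c$ has the sign of $\delta$. We use $\beta$ and $\delta$ interchangeably as parameters.

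\subsection{The solution issued from the origin}
Near $Z=v=0$, equation \eqref{eq:v} reads $Zv_Z=-kv+(d-\beta\ell)Z$ up to cubic terms. By the Briot--Bouquet theorem it has a unique holomorphic solution with $v=0$ at $Z=0$, namely
\begin{equation}\label{eq:origin}
v_\beta=\frac{d-\beta\ell}{d}Z+O(Z^3).
\end{equation}
This solution is odd in $Z$ and holomorphic in $\beta$. It vanishes identically if $\beta=d/\ell$.

\begin{lem}\label{lem:origin}
Let $0<\beta<d/\ell$. Then $v_\beta$ extends to $z>\max(\delta,0)$. On this interval it is decreasing in $z$ and satisfies $0<v_\beta<c$ and $P(v_\beta)>kzv_\beta$. If $\delta\le0$, then $v_\beta\to v_P$ as $z\downarrow0$.
\end{lem}

\begin{proof}
Let $\Theta=P(v_\beta)-kzv_\beta$. By \eqref{eq:origin}, $\Theta>0$ for large $z$. We now let $z$ decrease. While $\Theta>0$ and $v_\beta<c$, we have $dv_\beta/dz<0$. At a first zero of $\Theta$ with $v_\beta<c$, we would have $dv_\beta/dz=0$ and hence $d\Theta/dz=-kv_\beta<0$. This is impossible, since $\Theta>0$ for larger $z$. Moreover $v_\beta$ cannot approach $c$ at a point $z>\delta$, because there $\Theta$ would tend to $kc(\delta-z)<0$. This proves the first two assertions.

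Suppose $\delta\le0$. The limit $v_0$ of $v_\beta$ at $z=0$ satisfies $P(v_0)\ge0$. If $P(v_0)>0$, then $-dv_\beta/dz\gtrsim1/z$ near $z=0$, which is not integrable. Hence $v_0=v_P$.
\end{proof}

The next lemma concerns $\beta>\beta_*$, where there is no smooth profile. It will exclude a degenerate case in Section \ref{sec:sonic}.

\begin{lem}\label{lem:branch}
There is no open interval $I\subset(\beta_*,d/\ell)$ such that $v_\beta$ extends analytically across $z=0$ for every $\beta\in I$.
\end{lem}

\begin{proof}
Fix $\beta_0\in(\beta_*,d/\ell]$, so that $v_P(\beta_0)<c$. Near $(z,v,\beta)=(0,v_P(\beta_0),\beta_0)$, equation \eqref{eq:v} has the form $zv_z=G(z,v,\beta)$, where $G$ is holomorphic and vanishes at this point. By Lemma \ref{lem:origin}, $v_\beta(z_0)\le v_\beta(z)\le v_P(\beta)$ for $0<z\le z_0$. So if $z_0$ is small and $\beta\le d/\ell$ is close to $\beta_0$, then $v_\beta$ stays close to $v_P(\beta_0)$ on $(0,z_0]$.

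On a circle $|z|=\mathrm{const}$ the equation reads $dv/d\arg z=iG$. Therefore $v_\beta$ has a bounded analytic continuation to $\{0<|z|\le z_0,\ 0\le\arg z\le2\pi\}$. By Riemann's theorem on removable singularities, $v_\beta$ is analytic at $z=0$ if and only if
\[
\mathcal M(\beta):=v_\beta(z_0e^{2\pi i})-v_\beta(z_0)=0 .
\]
The function $\mathcal M$ is analytic near $\beta_0$. Thus the set of such $\beta$ is locally the zero set of an analytic function. If it contains an interval, it is all of $(\beta_*,d/\ell]$, and $\mathcal M\equiv0$ near $\beta_0=d/\ell$.

In that case $\dot v=-\ell^{-1}\pa_\beta v_\beta|_{\beta=d/\ell}$ is single-valued around $Z=1$. Linearizing \eqref{eq:v} at $v=0$ gives $(1-Z^2)\dot v_Z=1-k\dot v/Z$. Hence
\[
\dot v=\sum_{j\ge0}a_jZ^{2j+1},\qquad a_0=\frac1d,\qquad (2j+1+k)\,a_j=(2j-1)\,a_{j-1}.
\]
So $a_j>0$ and $a_j\asymp j^{-1-k/2}$. It follows that $\dot v$ is bounded on $[0,1)$, and then on small circles around $Z=1$ by the linear equation. Being single-valued, $\dot v$ is analytic at $Z=1$. But the series has positive coefficients and radius of convergence $1$, so $Z=1$ is singular by Pringsheim's theorem. This is a contradiction.
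\end{proof}

\subsection{Renormalization}
At $\delta=0$ the sonic point $(\delta,c)$ collides with the point $(0,v_P)$. We blow up both points at once. By the implicit function theorem, there is a holomorphic function $v^0(z,\delta)$ near $(0,0)$ with
\[
P(v^0)=kzv^0,\qquad v^0(0,0)=c .
\]
It satisfies $v^0(0,\delta)=v_P$ and $v^0(\delta,\delta)=c$. Hence $c-v^0=(z-\delta)A(z,\delta)$ with $A$ holomorphic, and
\[
A_0:=A(0,0)=-\pa_zv^0(0,0)=kc/|P'(c)|>0 .
\]
We substitute $v=v^0-z(z-\delta)y$ in \eqref{eq:v}. Then
\begin{equation}\label{eq:factor}
c-v=(z-\delta)(A+zy),\qquad kzv-P(v)=(v-v^0)\big(k(1+z)-\ell b(v+v^0)\big).
\end{equation}
After division by $z(z-\delta)$, the equation becomes
\begin{equation}\label{eq:y}
z(z-\delta)\,y_z=\frac{\Gamma y}{A+zy}+\pa_zv^0-(2z-\delta)y,\qquad
\Gamma=\frac{(1-v^2)\big(k(1+z)-\ell b(v+v^0)\big)}{\ell(2+z)(c+v)} .
\end{equation}
At $z=\delta=0$ and $v=c$, the factor $\Gamma$ equals $\Gamma_0=(1-c^2)|P'(c)|/(4\ell c)>0$. Put $\lambda=\Gamma_0/A_0$, $y_0=A_0/\lambda$ and $\eta=y-y_0$. Then \eqref{eq:y} takes the form
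\begin{equation}\label{eq:eta}
z(z-\delta)\,\eta_z=F(z,\delta,\eta),\qquad |F-\lambda\eta|+|F_\eta-\lambda|\le C(|z|+|\delta|).
\end{equation}
Here $F$ is holomorphic for $|\eta|<3$ and small $z,\delta$, and it is real for real arguments. We denote by $\eo_\delta$ the function $\eta$ that corresponds to $v_\beta$.

\begin{lem}\label{lem:enter}
We have $\eo_0(z)\to0$ as $z\downarrow0$.
\end{lem}

\begin{proof}
Let $\delta=0$. By Lemma \ref{lem:origin} and \eqref{eq:factor}, $y>0$ for small $z$, and $z^2y\to0$. Hence $z(A+zy)\to0$, and \eqref{eq:y} gives
\[
z^2y_z=\frac{(\Gamma_0+o(1))\,y}{A_0+zy}-A_0+o(1).
\]
Fix $\epsilon>0$ and let $z$ be small. Where $y\le y_0-\epsilon$, we have $z^2y_z\le-c_\epsilon<0$. Where $y\ge y_0+\epsilon$, we have $z^2y_z\ge c_\epsilon y/(A_0+zy)$, and so $zy_z\ge y$. Therefore, as $z$ decreases to $0$, the function $y$ enters $[y_0-\epsilon,y_0+\epsilon]$ and stays there.
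\end{proof}

\subsection{Outline of the proof}
In Section \ref{sec:sonic} we continue $\eo_\delta$ around the sonic point through the upper half plane. For a sequence of values of $\delta$ it returns to the real axis with real values, so that it is analytic at the sonic point. We can also prescribe the side of the separatrix on which it returns. This gives Theorem \ref{thm:profile}.

In Section \ref{sec:approx} we construct an approximate solution of \eqref{eq:wave} whose error vanishes to infinite order at the singularity. We linearize around it in the coordinates $(\phi,\psi)$, where $\psi$ labels the fluid trajectories. The model for the linearized equation is
\[
u_{\psi\psi}+Hu=f,\qquad H=-\pa_\phi^2-pQ^{p-1}(\phi).
\]
As an evolution in $\phi$, it is unstable for spatial frequencies in the spectral gaps of $H$. As an evolution in $\psi$, it is a stable wave equation on the nonnegative spectrum of $H$, whatever the gaps are. The negative spectrum is separated from $0$, and on it the equation is elliptic. In Section \ref{sec:linear} we prove a weighted estimate for the corresponding boundary value problem. In Section \ref{sec:proof} we solve the nonlinear problem and prove Theorem \ref{thm:main}.

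\section{Smooth solutions through the sonic point}\label{sec:sonic}

\subsection{Complex time}
For $\delta>0$, the map
\[
z(\tau)=\frac{\delta}{1-e^{\delta\tau}}
\]
sends the strip $0<\im\tau<\pi/\delta$ conformally onto the upper half plane. It maps the positive axis to $\{z<0\}$, the negative axis to $\{z>\delta\}$, and the line $\im\tau=\pi/\delta$ to $(0,\delta)$. The ends $\re\tau\to+\infty$ and $\re\tau\to-\infty$ correspond to $z=0$ and $z=\delta$ respectively. For $\delta=0$ we use the limit $z=-1/\tau$ on the upper half plane. In both cases \eqref{eq:eta} becomes
\begin{equation}\label{eq:tau}
\eta_\tau=F(z(\tau),\delta,\eta).
\end{equation}

On the closed strip we have $|z|\les\delta+|\tau|^{-1}$. So we can choose $R$ large such that, for small $\delta\ge0$,
\begin{equation}\label{eq:tenth}
|F-\lambda\eta|+|F_\eta-\lambda|\le\frac\lambda{10}\qquad\text{for }|\eta|\le2\text{ and }\tau\in\cD_\delta,
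\end{equation}
where
\[
\cD_\delta=\{0\le\im\tau\le\pi/\delta,\ |\re\tau|+\im\tau\ge R\}.
\]
If $|\tau|\le R\le1/\delta$, then $|z|\ge1/(2R)$. Hence, with $r_1=1/(4R)$, the image of $\cD_\delta$ contains the half disk $\{|z|\le r_1,\ \im z\ge0\}$, except for the points $0$ and $\delta$.

By Lemma \ref{lem:enter}, we can take $R$ so large that $|\eo_0(r_1)|\le1/2$. The value $\eo_\delta(r_1)$ is holomorphic in $\delta$ near $0$, so $|\eo_\delta(r_1)|\le1$ for small $\delta$. We regard solutions as functions of $z$ or of $\tau$, as convenient.

\begin{lem}\label{lem:sep}
For small $\delta\ge0$, equation \eqref{eq:tau} has a holomorphic solution $\es_\delta$ on $\cD_\delta$ with $|\es_\delta|\le1$. It is continuous in $(\delta,\tau)$. It is real on $[R,\infty)$ and, if $\delta>0$, on the line $\im\tau=\pi/\delta$.
\end{lem}

\begin{proof}
For $\tau\in\cD_\delta$ we define a path $\gamma_\tau\subset\cD_\delta$ from $\tau$ to infinity. If $\re\tau\ge0$ or $\im\tau\ge R$, it is the horizontal ray to the right. Otherwise it runs in the direction $e^{i\pi/4}$ up to the line $\im\tau=R$, and then horizontally to the right. Consider the equation
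\[
\eta(\tau)=-\int_{\gamma_\tau}e^{\lambda(\tau-\tau')}\big(F-\lambda\eta\big)(\tau')\,d\tau'
\]
in the unit ball of the bounded continuous functions on $\cD_\delta$ that are holomorphic in the interior. By Cauchy's theorem the path may be deformed, so the right side is again holomorphic. Since $\int_{\gamma_\tau}|e^{\lambda(\tau-\tau')}|\,|d\tau'|\le\sqrt2/\lambda$, \eqref{eq:tenth} shows that the right side is a contraction of the ball. Its fixed point solves \eqref{eq:tau}. The Picard iterates starting from $0$ converge uniformly, and they have the stated continuity and reality properties.
\end{proof}

Let $\tau_1=\tau_1(\delta)\le-4R$ be the real point with $z(\tau_1)=r_1$. Along a ray with direction $e^{i\vartheta}$, $3\pi/4\le\vartheta\le\pi$, \eqref{eq:tenth} shows that $|\eta|$ is strictly decreasing whenever $|\eta|=1$. Hence $\eo_\delta$ continues from $\tau_1$ to the convex set
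\[
S_\delta=\{0\le\im\tau\le\pi/\delta,\ \re\tau+\im\tau\le\tau_1\}\subset\cD_\delta ,
\]
and $|\eo_\delta|\le1$ there. For $\delta>0$, this set contains the point $\tau_2=\tau_1+(i-1)\pi/\delta$, and its image contains a punctured upper half neighborhood of $z=\delta$. We define
\[
E_j(\delta)=(\eo_\delta-\es_\delta)(\tau_j),\qquad j=1,2 .
\]

\subsection{The winding argument}

\begin{lem}\label{lem:nowind}
For all small $\delta>0$ we have $E_1(\delta)\ne0$, and a continuous branch of $\arg E_1(\delta)$ stays bounded as $\delta\downarrow0$.
\end{lem}

\begin{proof}
The function $E_1$ is continuous at $\delta=0$, so we may assume $E_1(0)=0$. Then $\eo_0$ continues along the upper half of the circle $|z|=r_1$, where it equals $\es_0$. By reflection it also continues along the lower half. By analytic dependence on parameters, for all complex $\delta$ in a small disk the continuation $\eo_\delta(r_1e^{i\vartheta})$ exists for $|\vartheta|\le\pi$. It is bounded by $2$ and holomorphic in $\delta$.

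Suppose that $E_1(\delta_j)=0$ for a sequence $\delta_j\downarrow0$. For $\delta=\delta_j$, the solution $\eo_\delta=\es_\delta$ is bounded and holomorphic in the upper half disk. It is real on each of the intervals $(-r_1,0)$, $(0,\delta)$ and $(\delta,r_1)$. By Schwarz reflection and Riemann's theorem, it is holomorphic in the whole disk. Therefore the holomorphic functions of $\delta$
\[
\eo_\delta(r_1e^{i\pi})-\eo_\delta(r_1e^{-i\pi})\qquad\text{and}\qquad\int_{-\pi}^\pi\eo_\delta(r_1e^{i\vartheta})e^{in\vartheta}\,d\vartheta,\quad n\ge1,
\]
vanish at $\delta_j$ for all large $j$, and so they vanish identically. Thus, for \emph{every} small $\delta$, the function $\eo_\delta$ is single-valued on the circle and extends holomorphically to the disk. The extension is bounded by $2$ and solves \eqref{eq:eta}. For $\delta<0$ this says that $v_\beta$ is analytic at $z=0$ for all $\beta$ slightly larger than $\beta_*$, which contradicts Lemma \ref{lem:branch}. So $E_1(\delta)\neq0$ for small $\delta>0$.

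The difference $\eo_\delta-\es_\delta$ solves a linear homogeneous equation along the upper half circle. Hence
\[
G(\delta):=\eo_\delta(r_1e^{i\pi})-\es_\delta(-r_1)=E_1(\delta)\,e^{I(\delta)},
\]
where $I$ is continuous up to $\delta=0$. Since $\es_\delta(-r_1)$ is real, $\im G(\delta)=\im\eo_\delta(r_1e^{i\pi})$. This is a real-analytic function of $\delta$ near $0$, so it does not change sign for small $\delta>0$. Thus $G$ is nonzero and stays in a closed half plane. Its argument is therefore bounded, and so is that of $E_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
\textbf{Crossing the sonic point.} On $S_\delta$, the difference $\eo_\delta-\es_\delta$ solves a linear equation $E_\tau=aE$, where $|a-\lambda|\le\lambda/10$ by \eqref{eq:tenth}. Hence
\[
E_2=E_1\exp\int_{\tau_1}^{\tau_2}a\,d\tau,\qquad \im\int_{\tau_1}^{\tau_2}a\,d\tau\ge\Big(1-\frac{\sqrt2}{10}\Big)\frac{\pi\lambda}\delta ,
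\]
and the integral is continuous in $\delta>0$. By Lemma \ref{lem:nowind}, $E_2\ne0$ and a continuous branch of $\arg E_2$ tends to $+\infty$ as $\delta\downarrow0$. So there is a sequence $\delta_j\downarrow0$ along which $E_2$ is real and negative. We fix $\delta=\delta_j$.

Since $\es_\delta(\tau_2)$ is real, so is $\eo_\delta(\tau_2)$. Therefore $\eo_\delta$ is real on $[z_2,\delta)$, where $z_2=z(\tau_2)\in(0,\delta)$. It is also real on $(\delta,r_1]$, and it is bounded and holomorphic in an upper half neighborhood of $\delta$. By reflection it is analytic at $z=\delta$. This continues $v=v_\beta$ analytically to $[z_2,\infty)$.

\smallskip\noindent
\textbf{Reaching the light cone.} Let $v^{\rm s}$ be the solution of \eqref{eq:v} on $(0,\delta)$ that corresponds to $\es_\delta$. By \eqref{eq:factor}, $c<v^{\rm s}<1$. Also $v^{\rm s}\to v_P$ as $z\downarrow0$. At $z=z_2$ we have $v<1$ and
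\[
v-v^{\rm s}=z_2(\delta-z_2)E_2 .
\]
The argument of $E_2$ passes through every large value, so we may equally well choose the sequence $\delta_j$ with $E_2$ real and \emph{positive}; the previous step used only that $E_2$ is real. We make this choice, so that $v>v^{\rm s}$ at $z_2$. Equation \eqref{eq:v} is regular for $z>0$ and $v>c$, and $v\equiv1$ is a solution. Hence $v$ extends to $(0,z_2]$ with $v^{\rm s}<v<1$.

In the variable $\xi=-\log z$, the equation reads
\[
\frac{dv}{d\xi}=\frac{(1-v^2)(P(v)-kzv)}{(2+z)(1-\ell v^2)} .
\]
The $v$-derivative of the right side is positive at $(z,v)=(0,v_P)$, so two distinct solutions cannot both tend to $v_P$. Hence $v\ge v_P$ at some point. For $v_P\le v<1$ the right side is positive, and its limit at $z=0$ is positive if $v_P<v<1$. It follows that $v\to1$. Since $P(1)=1-\ell$,
\[
\frac d{d\xi}\log(1-v)=-1+O(z+1-v).
\]
So $1-v$ decays exponentially in $\xi$, the error term is integrable, and $(1-v)/z$ has a limit in $(0,\infty)$. The function $V=(Z-v)/(1-Zv)$ is analytic on $[0,1)$ and odd, with $|V|<1$, and $V<Z$ for $Z>0$. From
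\[
\frac{1+V}{1-V}=\frac{1+Z}{1-Z}\cdot\frac{1-v}{1+v}
\]
we see that $V$ has a limit in $(-1,1)$ as $Z\uparrow1$.

\smallskip\noindent
\textbf{The exterior region.} For $Z\ge1$, $|V|\le1$ and $(Z,V)\ne(1,1)$,
\[
(1-ZV)^2-\ell(Z-V)^2=(1-Z^2)(1-V^2)-(\ell-1)(Z-V)^2<0 .
\]
So \eqref{eq:ODE} is regular there, and $V\equiv\pm1$ are solutions for $Z>1$. Thus $V$ continues analytically to $[0,\infty)$ with $|V|<1$.
\end{proof}

\section{The approximate solution}\label{sec:approx}

From now on $(d,p)$ and $(\beta,V)$ are as in Theorem \ref{thm:main}, so $b>0$. At a point where $ZV=1$, equation \eqref{eq:ODE} gives $V'=-\beta V^2$, and so $(ZV)'=-bV<0$. Hence $ZV<1$ everywhere, and the profiles \eqref{eq:hat} are smooth, even and positive.

Put $\e=s^b$. We work in the region $Z\le3$ with $s$ small. A smooth radial function is a \emph{symbol of order $\mu$} if all its derivatives with respect to $(\log s,x/s)$, including the function itself, are $O(\e^{-\mu})$. It is \emph{flat} if it is a symbol of every order. We write $f\les g$ for $f\le Cg$, and $f\asymp g$ if also $g\les f$.

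\subsection{The Hill operator}
Let $q=pQ^{p-1}$ and $H=-\pa_\theta^2-q(\theta)$. The potential $q$ has period $\pi$. We call $f$ antiperiodic if $f(\theta+\pi)=-f(\theta)$.

\begin{lem}\label{lem:hill}
There is $c_0>0$ such that the spectrum of $H$ on $L^2(\R)$ does not meet $(-c_0,0)$. On antiperiodic functions, the kernel of $H$ is spanned by $Q'$.
\end{lem}

\begin{proof}
We use standard Floquet theory \cite[Chapters 2, 3 and 5]{Ea}. Let $\mu_0\le\mu_1<\mu_2\le\cdots$ be the antiperiodic eigenvalues. The interval $(\mu_0,\mu_1)$ lies outside the spectrum on $L^2(\R)$. The eigenfunctions of $\mu_{2j}$ and $\mu_{2j+1}$ have exactly $2j+1$ zeros in $[0,\pi)$.

Now $HQ'=0$, and $Q'$ is antiperiodic with one zero in $[0,\pi)$. So $0\in\{\mu_0,\mu_1\}$. The function $Q$ is also antiperiodic, and $\int_0^\pi Q\,HQ=-(p-1)\int_0^\pi Q^{p+1}<0$. Hence $\mu_0<0=\mu_1$.
\end{proof}

\subsection{Expansion to all orders}
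Let $\mathcal X_\mu$ be the space of finite sums $s^\mu\sum_if_i(Z)(\log s)^i$, where the $f_i$ are smooth even real functions on $\R$. The linearization at $\phi_0$ of the map $\phi\mapsto\pa\cdot(\rho^2\pa\phi)$, with $\rho^{p-1}=-\pa\phi\cdot\pa\phi$, is
\[
\mathsf L\varphi=\pa\cdot\Big(\rho_0^2\,\pa\varphi-\frac4{p-1}\rho_0^{3-p}(\pa\phi_0\cdot\pa\varphi)\,\pa\phi_0\Big).
\]

\begin{prop}[{\cite[Proposition 2.4]{SWZ2}}]\label{prop:SWZ}
Let $d\ge4$, let $p$ be odd, and let $1<\beta<\beta_*$. Suppose that \eqref{eq:ODE} has a smooth odd solution $V:\R\to(-1,1)$. Then $\mathsf L:\mathcal X_\mu\to\mathcal X_{\mu-\beta(\ell-1)-2}$ is surjective for every $\mu\in\R$.
\end{prop}

The result is stated in \cite{SWZ2} for complex-valued functions, and we take real parts.

\begin{prop}\label{prop:approx}
There are a phase $\phi(t,x)$ and a smooth function $U(t,x,\theta)$, antiperiodic in $\theta$, with the following properties. The difference $\phi-\phi_0$ is a symbol of order $-1/2$. The function $U-Q$ and its $\theta$-derivatives are symbols of order $-2$, uniformly in $\theta$. Finally, if
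\[
m=(-\pa\phi\cdot\pa\phi)^{1/2},\qquad \rho=m^{\frac2{p-1}},\qquad w_*=\rho\,U(t,x,\phi(t,x)),
\]
then $\Box w_*-w_*^p$ is flat.
\end{prop}

\begin{proof}
We have $\Box w_*-w_*^p=m^2\rho\,\mathcal E|_{\theta=\phi}$, where
\[
\mathcal E=-U_{\theta\theta}-U^p+\frac{\pa\cdot(\rho^2\pa\phi)}{m^2\rho^2}\,U_\theta+\frac2{m^2}\,\pa\phi\cdot\pa U_\theta+\frac{\Box(\rho U)}{m^2\rho}
\]
and $\pa,\Box$ act at fixed $\theta$. We first solve $\mathcal E=0$ in formal series
\[
\phi=\phi_0+\sum_{j\ge1}\e^{j-1}\varphi_j,\qquad U=Q+\sum_{j\ge2}\e^jU_j ,
\]
with $\varphi_j\in\mathcal X_0$. Each $U_j$ is a polynomial in $\log s$ whose coefficients are smooth in $(Z,\theta)$, even in $Z$ and antiperiodic in $\theta$.

The operator $m^{-2}\pa\phi\cdot\pa$ raises the power of $\e$ by one, and $m^{-2}\Box$ raises it by two. Since $\phi_0$ solves \eqref{eq:euler}, $\mathcal E$ has no terms of order $\e^0$ or $\e^1$. For $j\ge2$, the term of order $\e^j$ is
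\[
\e^jHU_j+\rho_0^{-p-1}\,\mathsf L(\e^{j-2}\varphi_{j-1})\,Q'+\e^jG_j .
\]
Here $G_j$ is of the same form as $U_j$, and it depends only on the $\varphi_i$ with $i\le j-2$ and the $U_i$ with $i\le j-1$. The operator $\rho_0^{-p-1}\mathsf L$ maps $\mathcal X_{(j-2)b}$ onto $\mathcal X_{jb}$, by Proposition \ref{prop:SWZ}. So we can choose $\varphi_{j-1}$ to cancel the component of $G_j$ along $Q'$. By Lemma \ref{lem:hill}, we can then choose $U_j$ to cancel the rest.

For $j=2$ we have $\e^2G_2=\rho_0^{-p}(\Box\rho_0)\,Q$, which is orthogonal to $Q'$. We therefore take $\varphi_1=0$, and $U_2$ contains no logarithm. By Borel's lemma there are smooth functions $\phi$ and $U$ that have these series as asymptotic expansions, together with all their derivatives. They have the stated properties.
\end{proof}

\subsection{Coordinates adapted to the fluid}
Note that $\phi\asymp\e^{-1}$. By \eqref{eq:origin}, $V'(0)=\beta\ell/d<1$. Put $\nu=(1-V'(0))/b>0$.

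\begin{lem}\label{lem:coord}
For $\phi\ge\phi_*$, with $\phi_*$ large, there is a function $\psi=\phi^{-\nu}\zeta$ such that $\pa\phi\cdot\pa\psi=0$. The quotient $\zeta/Z\asymp1$ is a symbol of order $0$. We have $\pa_Z\zeta\asymp1$ at fixed $\phi$, and $\pa_r\psi\asymp\phi^{-\nu}/s$. Moreover, for some $\zeta_1<1$, we have $\zeta\le\zeta_1$ if $Z\le1$, and $\zeta>1$ if $Z=3$.
\end{lem}

\begin{proof}
Let $X$ be the multiple of the Lorentzian gradient of $\phi$ that satisfies $X\log\phi=1$. In the coordinates $(\log\phi,Z)$,
\[
X=\pa_{\log\phi}+Z\big(\Omega(Z)+O(\phi^{-1})\big)\pa_Z,\qquad \Omega=\frac{(Z-V)(1-ZV)}{bZ(1-V^2)} ,
\]
where the error is a symbol of order $-1$. The function $\Omega$ is smooth, even and positive, and $\Omega(0)=\nu$. So there is a smooth odd function $\zeta_0(Z)$ with $\zeta_0'>0$, $Z\Omega\zeta_0'=\nu\zeta_0$ and $\zeta_0(2)=1$. In the coordinates $(\log\phi,\zeta_0)$ we have $X=\pa_{\log\phi}+\zeta_0(\nu+e_1)\pa_{\zeta_0}$, where $e_1$ is a symbol of order $-1$.

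Solve $X\xi=e_1$ with $\xi=0$ on $\phi=\phi_*$. This is possible because backward trajectories of $X$ stay in $Z\le3$. For $j\ge0$,
\[
(X+j\nu)\,\pa_{\zeta_0}^j\xi=O(\phi^{-1})\Big(1+\sum_{1\le i\le j}|\pa_{\zeta_0}^i\xi|\Big).
\]
Since $\nu>0$ and $\phi^{-1}$ is integrable in $\log\phi$, all these derivatives are $O_j(\phi_*^{-1})$. The equation then gives the same bound for derivatives that involve $\log\phi$.

Put $\zeta=\zeta_0e^{-\xi}$. Then $X\psi=0$. The remaining claims hold for $\phi_0^{-\nu}\zeta_0$, whose logarithmic $Z$-derivative at fixed $s$ is $b\nu/(Z-V)$. They persist if $\phi_*$ is large.
\end{proof}

We fix $\phi_*$ and use $(\phi,\psi)$ as coordinates on $\{\zeta\le1\}$. Let
\[
B=\frac m{(\pa\psi\cdot\pa\psi)^{1/2}},\qquad K=B\Big(\frac r\psi\Big)^k .
\]
Both are symbols, each comparable to a power of $\phi$, and $B\asymp\phi^{1+\nu}$. The derivative $\pa_\phi$ lowers the order of a symbol by $1$. The operators $\pa_\psi^2$ and $\psi^{-1}\pa_\psi$ raise it by $2\nu$.

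The Minkowski metric is $m^{-2}(-d\phi^2+B^2d\psi^2)+r^2g_{S^k}$. Hence, for radial $h$,
\[
m^{-2}\Box h=-K^{-1}(Kh_\phi)_\phi+(K\psi^k)^{-1}\big(K\psi^kB^{-2}h_\psi\big)_\psi .
\]
The substitution $h=K^{-1/2}u$ removes $K$, at the cost of a potential of size $O(\phi^{-2})$. Also $pm^{-2}w_*^{p-1}=pU^{p-1}=q(\phi)+O(\phi^{-2})$. So $w_*+K^{-1/2}u$ solves \eqref{eq:wave} if and only if
\begin{equation}\label{eq:u}
\cL u:=\psi^{-k}\big(\psi^kB^{-2}u_\psi\big)_\psi+Hu=\sum_{j=0}^p\kappa_ju^j,\qquad H=-\pa_\phi^2-q(\phi).
\end{equation}
The coefficients $\kappa_j$ are smooth and even in $\psi$, and they satisfy
\begin{equation}\label{eq:kappa}
|\kappa_0|\les_N\phi^{-N}\ \text{ for all }N,\qquad|\kappa_1|\les\phi^{-2},\qquad|\kappa_j|\les\phi^C\quad(j\ge2).
\end{equation}

\section{The linear problem in the radial direction}\label{sec:linear}

\subsection{The truncated problem}
Let $L\ge\phi_*$ be large and let $n\ge10L$ be an integer. In this section, implicit constants are independent of $L$ and $n$ unless stated otherwise. The symbol $o(1)$ denotes a quantity that tends to $0$ as $L\to\infty$, uniformly in $n$.

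We let $\phi$ vary in $\T_n=\R/2\pi n\mathbb Z$ and $\psi$ in $[0,\psi_1]$, where $\psi_1=L^{-\nu}$. Choose a smooth function $\sigma:\T_n\to[L,\infty)$ with
\[
\sigma(\phi)=\phi\ \text{ on }[2L,n],\qquad|\sigma'|\les1,\qquad|\sigma''|\les\sigma^{-1},
\]
and put $\zeta=\sigma^\nu\psi$. Choose a cutoff $\chi=\chi_1(\zeta)\chi_2(\phi)$ with values in $[0,1]$ and with $|\chi_2^{(j)}|\les_j\phi^{-j}$. We require that it be supported in $\{\zeta\le1,\ 2L\le\phi\le n\}$ and equal to $1$ on $\{\zeta\le\zeta_1,\ 3L\le\phi\le n/2\}$. We replace $B$ by $\chi B+(1-\chi)\sigma^{1+\nu}$, and we keep the notation $B$ and $\cL$.

Let $\Pi$ be the spectral projection of $H$ on $L^2(\T_n)$ onto the negative spectrum. It has finite rank. We study the boundary value problem
\begin{equation}\label{eq:BVP}
\cL u=f,\qquad u=\Pi u\ \text{ and }\ u_\psi=0\ \text{ at }\psi=0,\qquad \Pi u=0\ \text{ at }\psi=\psi_1 .
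\end{equation}

\subsection{Weighted inequalities for the Hill operator}
The spectrum of $H$ on $\T_n$ is contained in its spectrum on $\R$. By Lemma \ref{lem:hill}, $-C\Pi\le H\Pi\le-c_0\Pi$ and $H(1-\Pi)\ge0$. The kernel $\mathsf K$ of $\Pi$ satisfies
\begin{equation}\label{eq:kernel}
|\pa_\phi^j\mathsf K(\phi,\phi')|\les_je^{-c_1|\phi-\phi'|}
\end{equation}
for some $c_1>0$, where $|\cdot|$ is the distance on $\T_n$. Indeed, on $\R$ we have $H^j\Pi=\frac1{2\pi i}\oint z^j(z-H)^{-1}dz$, for a contour that avoids the spectrum. Along this contour the Green function decays exponentially, by Floquet theory. This bounds $H^j\mathsf K$ for all $j$, and hence the derivatives of $\mathsf K$. The kernel on $\T_n$ is the periodization of the kernel on $\R$.

\begin{lem}\label{lem:weight}
Let $a,\omega$ be positive functions on $\T_n$ with $|a'|+|a''|\le C_0\omega a$. Suppose that $\omega+|\omega'|/\omega$ is sufficiently small in terms of $C_0$. Then, for real $u$ and with $\mathcal O=\int\omega au^2$,
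\begin{align}
\int a\,u\,\Pi u&\ge-C\mathcal O,\label{eq:wa}\\
\int a\,Hu\,\Pi u&\le-c_0\int a(\Pi u)^2+C\mathcal O,\label{eq:wb}\\
\int a\,(u_\phi^2-qu^2)&\ge-C\int a(\Pi u)^2-C\mathcal O.\label{eq:wc}
\end{align}
If $u=\Pi u$, then also
\begin{equation}\label{eq:wd}
\int a\,(u_\phi^2-qu^2)\le-\frac{c_0}2\int au^2 .
\end{equation}
\end{lem}

\begin{proof}
The hypotheses give $|a(\phi')/a(\phi)-1|\les\omega(\phi)e^{c_1|\phi-\phi'|/8}$ and $\omega(\phi')\le\omega(\phi)e^{c_1|\phi-\phi'|/8}$. By \eqref{eq:kernel}, the kernels of $a\Pi$ and of $\Pi a\Pi$ differ from that of $a^{1/2}\Pi a^{1/2}$ by at most
\[
C(\omega a)^{1/2}(\phi)\,(\omega a)^{1/2}(\phi')\,e^{-c_1|\phi-\phi'|/4}.
\]
The same bound holds for the difference between the kernels of $Ha\Pi$ and $a^{1/2}H\Pi a^{1/2}$. Put $\tilde u=a^{1/2}u$. By Schur's test, up to errors $O(\mathcal O)$ we have
\[
\int a\,u\,\Pi u=\|\Pi\tilde u\|_2^2,\qquad\int a(\Pi u)^2=\|\Pi\tilde u\|_2^2,\qquad\int a\,Hu\,\Pi u=\langle H\Pi\tilde u,\tilde u\rangle .
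\]
Integration by parts gives $\int a(u_\phi^2-qu^2)=\langle H\tilde u,\tilde u\rangle+O(\mathcal O)$. The spectral bounds above now yield \eqref{eq:wa}--\eqref{eq:wc}. Finally, \eqref{eq:wd} follows from \eqref{eq:wb} and the identity $\int a(u_\phi^2-qu^2)=\int a\,u\,Hu+\frac12\int a''u^2$.
\end{proof}

\subsection{The weight}
Fix a smooth function $g$ on $[1,\infty)$, independent of $L$ and $n$, such that
\[
1\le g'(y)\le y,\qquad g'(y)\to\infty\ \text{ as }y\to\infty,\qquad|g''|+|g'''|\le1,
\]
and
\begin{equation}\label{eq:g}
e^{g((\nu+1)\log\phi)}\sup_{\zeta\le1}|\kappa_0|\le1\qquad\text{for large }\phi .
\end{equation}
By \eqref{eq:kappa}, it suffices to let $g'$ grow slowly enough. Define
\[
\varrho=\big(\psi^2+\sigma^{-2\nu-3/2}\big)^{1/2},\qquad D=\sigma^{1+\nu}\varrho,\qquad W=e^{g(-\log\varrho)},\qquad\Lambda=g'(-\log\varrho),
\]
\[
M=-\pa_\psi W=\frac{\Lambda\psi}{\varrho^2}W,\qquad M_1=\frac M{\Lambda D^2},\qquad\mu=\frac1\psi+\frac{\Lambda\psi}{\varrho^2}.
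\]
Away from the axis, $D$ is the distance to the axis measured in wavelengths. Since $\varrho\le2L^{-\nu}$ and $\mu\ge2\Lambda^{1/2}/\varrho$, we have
\begin{equation}\label{eq:sizes}
D\ge\sigma^{1/4},\qquad\Lambda\les\log\sigma,\qquad\Lambda^{-1}=o(1),\qquad\varrho^{-1}=o(1)\mu,\qquad|M_\psi|\les\mu M .
\end{equation}
The modified coefficient $B$ satisfies
\begin{equation}\label{eq:B}
B\asymp\sigma^{1+\nu},\qquad|B_\phi|+|B_{\phi\phi}|\les\sigma^{-1}B,\qquad|B_\psi|\les\varrho^{-1}B .
\end{equation}
For the last bound, note that $B_\psi=0$ if $\zeta\ge1$, and $\sigma^\nu\les\varrho^{-1}$ if $\zeta\le1$.

The weights depend only weakly on $\phi$. Indeed, for $j=1,2$,
\[
|\pa_\phi^j\log\varrho|\les\sigma^{-2\nu-5/2}\varrho^{-2}=\sigma^{-1/2}D^{-2}.
\]
Hence, for large $L$ and each $\psi>0$, Lemma \ref{lem:weight} applies to $a=W$, $a=M$ and $a=M-M_1$ with
\[
\omega=\sigma^{-1/3}D^{-2}.
\]
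For $a=W$ it also applies at $\psi=0$. It applies to $a=B^{-2}M$ with $\sigma^{-1/3}$ in place of $\omega$.

\subsection{The main estimate}
Double integrals are taken with respect to $d\phi\,d\psi$. Set
\[
\|f\|^2=\iint W\varrho^{-1}D^2f^2 .
\]

\begin{prop}\label{prop:apriori}
For large $L$, every smooth solution of \eqref{eq:BVP} satisfies
\[
\|D^{-2}u\|^2+\int_{\psi=0}Wu^2+\iint\Big(\frac{W}{\psi B^2}u_\psi^2+M_1u_\phi^2\Big)\le o(1)\|f\|^2 .
\]
\end{prop}

\begin{proof}
Let
\[
\cA=\iint W\mu B^{-2}u_\psi^2+\int_{\psi=0}Wu^2 .
\]

\noindent\textbf{Step 1: a Hardy inequality.} Put $\tilde\varrho=\psi+\sigma^{-\nu-3/4}\asymp\varrho$. Since $W_\psi\le0$,
\[
\pa_\psi\big(W\tilde\varrho^{-2}u^2\big)\le-W\tilde\varrho^{-3}u^2+W\tilde\varrho^{-1}u_\psi^2 .
\]
We multiply by $\sigma^{-2-2\nu}$, integrate, and use \eqref{eq:sizes}. This gives
\begin{equation}\label{eq:hardy}
\|D^{-2}u\|^2+\int_{\psi=\psi_1}WD^{-2}u^2\les\iint W\varrho^{-1}B^{-2}u_\psi^2+\int_{\psi=0}WD^{-2}u^2\le o(1)\cA .
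\end{equation}
Both $\omega M$ and $M_1$ are at most $W\varrho^{-1}D^{-2}$. Hence
\begin{equation}\label{eq:hardy2}
\iint(\omega M+M_1)\,u^2\le o(1)\cA .
\end{equation}

\noindent\textbf{Step 2: the negative spectrum.} We multiply the equation by $M\,\Pi u$ and integrate by parts in $\psi$. There are no boundary terms, since $M=0$ at $\psi=0$ and $\Pi u=0$ at $\psi=\psi_1$. We obtain
\[
-\iint M\,Hu\,\Pi u=-\iint Mf\,\Pi u-\iint B^{-2}M\,u_\psi\Pi u_\psi-\iint B^{-2}\Big(M_\psi-\frac k\psi M\Big)u_\psi\Pi u .
\]
By \eqref{eq:wb} and \eqref{eq:hardy2}, the left side is at least $c_0\iint M(\Pi u)^2-o(1)\cA$. By \eqref{eq:wa} and the bound $M\le W\mu$, the second term on the right is at most $o(1)\cA$. For the other two terms we use the Cauchy--Schwarz inequality and \eqref{eq:sizes}, together with
\[
M\le\Lambda W\varrho^{-1}=o(1)\,W\varrho^{-1}D^2,\qquad B^{-2}M\mu\les\Lambda^2D^{-2}W=o(1)\,W .
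\]
We conclude that
\begin{equation}\label{eq:neg}
\iint M(\Pi u)^2\le o(1)\big(\cA+\|f\|^2\big).
\end{equation}

\noindent\textbf{Step 3: the energy identity.} Let
\[
\mathsf E(\psi)=\int W\big(B^{-2}u_\psi^2+u_\phi^2-qu^2\big)\,d\phi .
\]
We multiply the equation by $2Wu_\psi$. Since $q$ does not depend on $\psi$, we get
\begin{equation}\label{eq:energy}
\begin{aligned}
\mathsf E(\psi_1)-\mathsf E(0)&+\iint\Big(M+\frac{2k}\psi W-\frac{2B_\psi}BW\Big)B^{-2}u_\psi^2+\iint M(u_\phi^2-qu^2)\\
&=2\iint Wfu_\psi-2\iint W_\phi u_\phi u_\psi .
\end{aligned}
\end{equation}
The boundary conditions make both boundary terms harmless. Indeed, \eqref{eq:wd}, \eqref{eq:wc} and \eqref{eq:hardy} give
\[
-\mathsf E(0)\ge\frac{c_0}2\int_{\psi=0}Wu^2,\qquad\mathsf E(\psi_1)\ge-C\int_{\psi=\psi_1}\omega Wu^2\ge-o(1)\cA .
\]
By \eqref{eq:sizes} and \eqref{eq:B}, the bracket in the first double integral is at least $W\mu/2$. For the second double integral, we apply \eqref{eq:wc} with $a=M-M_1$, and then \eqref{eq:hardy2} and \eqref{eq:neg}. This gives
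\[
\iint M(u_\phi^2-qu^2)\ge\iint M_1u_\phi^2-o(1)\big(\cA+\|f\|^2\big).
\]

It remains to bound the right side of \eqref{eq:energy}. We have
\[
\Big|\iint Wfu_\psi\Big|\les\|f\|\Big(\iint W\varrho^{-1}B^{-2}u_\psi^2\Big)^{1/2}\le o(1)\big(\cA+\|f\|^2\big),
\]
and
\[
|W_\phi u_\phi u_\psi|\les\sigma^{-1/3}\,W\,\frac{\psi^{1/2}|u_\phi|}{\varrho D}\cdot\frac{|u_\psi|}{\psi^{1/2}B}\le o(1)\big(M_1u_\phi^2+W\mu B^{-2}u_\psi^2\big).
\]
Absorbing the small terms, we find $\cA+\iint M_1u_\phi^2\le o(1)\|f\|^2$. Together with \eqref{eq:hardy}, this proves the proposition.
\end{proof}

\begin{cor}\label{cor:sup}
Under the same hypotheses, for all $N,j\ge0$,
\begin{equation}\label{eq:sup}
\sup_{\zeta\le1}\sigma^N|u|\les_N\|f\|,\qquad\sup_{\psi=0}\sigma^N|\pa_\phi^ju|\les_{N,j}\|f\| .
\end{equation}
\end{cor}

\begin{proof}
On $\{\zeta\le3\}$ we have $\sigma^{-\nu-1}\le\varrho\les\sigma^{-\nu}$. So on this set $W\gtrsim_N\sigma^N$ for every $N$, while $B$, $D$ and $\varrho$ lie between fixed powers of $\sigma$. Proposition \ref{prop:apriori} therefore gives, for every $N$,
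\begin{equation}\label{eq:poly}
\int_{\psi=0}\sigma^Nu^2+\iint_{\zeta\le3}\sigma^N\big(u^2+\psi^{-1}u_\psi^2+\psi u_\phi^2+f^2\big)\les_N\|f\|^2 .
\end{equation}
Since $u=\Pi u$ on the axis, the second bound in \eqref{eq:sup} follows from \eqref{eq:kernel}.

Let $\Theta=\sigma^N\tilde\chi(\zeta)$, where $\tilde\chi\ge0$ is smooth and nonincreasing, equals $1$ on $[0,2]$, and vanishes on $[3,\infty)$. We multiply the equation by $2\Theta u_\psi$ and drop the terms with a favorable sign. This gives
\[
\frac d{d\psi}\int\Theta\big(B^{-2}u_\psi^2+u_\phi^2+u^2\big)\le2\int\Big(\Theta\frac{|B_\psi|}{B^3}u_\psi^2+|\Theta_\phi u_\phi u_\psi|+\Theta\,|f+(q+1)u|\,|u_\psi|\Big).
\]
The integral in $\psi$ of the right side is controlled by \eqref{eq:poly}, with a larger $N$. The value at $\psi=0$ is controlled by the second bound in \eqref{eq:sup}. The first bound in \eqref{eq:sup} now follows from the Sobolev inequality on unit intervals in $\phi$.
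\end{proof}

\subsection{Solvability}

\begin{prop}\label{prop:solve}
Let $L$ be large. For every smooth $f$ that is even in $\psi$, problem \eqref{eq:BVP} has a unique smooth solution $u=\cR f$, and it is even in $\psi$. The operator $\cR$ extends to all $f$ with $\|f\|<\infty$, and the extension obeys Proposition \ref{prop:apriori} and \eqref{eq:sup}. For each $j\ge0$ it maps $L^2_\psi H^j_\phi$ to $C_\psi H^{j+1}_\phi\cap C^1_\psi H^j_\phi$, with a norm that depends on $j$, $L$ and $n$.
\end{prop}

\begin{proof}
The equation $\cL u=f$ can be written as
\[
u_{\psi\psi}+\frac k\psi u_\psi=B^2(u_{\phi\phi}+qu+f)+\frac{2B_\psi}Bu_\psi .
\]
This is a wave equation with $\psi$ as the time variable. The singular term commutes with $\pa_\phi$ and has a favorable sign in the energy estimate. So the usual $H^j_\phi$ energy estimates hold, uniformly in the initial value of $\psi$.

Given $u_0\in\operatorname{Ran}\Pi$, the Cauchy problem with $(u,u_\psi)=(u_0,0)$ at $\psi=0$ has a unique smooth even solution. To construct it, we solve the equation as a formal series in $\psi^2$ and apply Borel's lemma. This reduces the problem to zero data and a source that vanishes to infinite order at $\psi=0$. We then solve with zero data at $\psi=\epsilon$ and let $\epsilon\to0$.

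For $f=0$, the map $u_0\mapsto\Pi u(\cdot,\psi_1)$ is a linear map of the finite-dimensional space $\operatorname{Ran}\Pi$ into itself. It is injective by Proposition \ref{prop:apriori}, and hence bijective. This gives existence and uniqueness for \eqref{eq:BVP}. For fixed $L$ and $n$, the norm $\|\cdot\|$ is equivalent to the $L^2$ norm. The remaining statements follow by density, the bound \eqref{eq:sup} on $u_0$, and the energy estimates.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The truncated nonlinear problem}
On the ball $\|f\|\le1$, consider the map
\[
\mathcal Tf=\chi\sum_{j=0}^p\kappa_j(\cR f)^j .
\]
By \eqref{eq:g} and \eqref{eq:kappa},
\[
\|\mathcal T0\|^2\les\int_{2L}^\infty\phi^C\sup_{\zeta\le1}|\kappa_0|\,d\phi=o(1).
\]
On the support of $\chi$ we have $D\les\sigma=\phi$. So \eqref{eq:kappa}, and \eqref{eq:sup} with $N$ large, give
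\[
|\mathcal Tf-\mathcal T\tilde f|\les D^{-2}|\cR(f-\tilde f)| .
\]
By Proposition \ref{prop:apriori}, $\|\mathcal Tf-\mathcal T\tilde f\|\le o(1)\|f-\tilde f\|$. We now fix $L$ so large that $\mathcal T$ is a contraction of the ball for every $n$. Let $f_n$ be its fixed point and let $u_n=\cR f_n$.

The function $u_n$ is smooth. Indeed, $H^j(\T_n)$ is an algebra for $j\ge1$, so Proposition \ref{prop:solve} and induction show that all $\phi$-derivatives of $u_n$ and $\pa_\psi u_n$ are continuous. Regard $\psi$ as $|y|$ with $y\in\R^d$. The equation then reads $\nabla_y\cdot(B^{-2}\nabla_yu_n)=f_n-Hu_n$. Elliptic regularity in $y$, applied inductively to all $\phi$-derivatives, shows that $u_n$ is smooth in $(\phi,y)$.

Choose $s_0>0$ and a sequence $s_n\to0$ such that $\chi=1$ on the region
\[
\mathcal K_n=\{s-r\ge s_n,\ s+r\le s_0\}.
\]
On $\mathcal K_n$, the function $h_n=K^{-1/2}u_n$ is smooth and radial, and by \eqref{eq:u} it solves
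\begin{equation}\label{eq:h}
\Box h_n=(w_*+h_n)^p-w_*^p-(\Box w_*-w_*^p).
\end{equation}
By \eqref{eq:sup}, for all $N$ and $j$,
\begin{equation}\label{eq:start}
|h_n|\les_Ns^N\ \text{ on }\mathcal K_n,\qquad|\pa_t^jh_n|\les_{N,j}s^N\ \text{ on }\mathcal K_n\cap\{r=0\},
\end{equation}
uniformly in $n$.

\subsection{Uniform regularity up to the light cone}
We propagate the second bound in \eqref{eq:start} away from the axis by a maximum principle.

\begin{lem}\label{lem:triangle}
Let $F$ be smooth and radial on the triangle $\triangle=\{(t',r'):0\le r'\le r-|t'-t|\}$. Then
\[
\big(|F_t|+|F_r|\big)(t,r)\le\sup_{\triangle\cap\{r'=0\}}|F_t|+r\sup_\triangle|\Box F| .
\]
\end{lem}

\begin{proof}
The functions $F_\pm=F_r\pm F_t$ satisfy $\max_\pm|F_\pm|=|F_t|+|F_r|$ and
\[
(\pa_{r'}\mp\pa_{t'})F_\pm=\Box F-\frac k{2r'}(F_++F_-).
\]
Let $A_1$ and $A_2$ be strictly larger than the two suprema in the statement. Suppose that $\max_\pm|F_\pm|=A_1+A_2r'$ at some point of $\triangle$, and take such a point with $r'$ minimal. Then $r'>0$, since $F_r=0$ on the axis. By symmetry we may assume $F_+=A_1+A_2r'\ge|F_-|$ at this point. Then $F_++F_-\ge0$, so $(\pa_{r'}-\pa_{t'})F_+<A_2$. Following the characteristic towards the axis, we find points of $\triangle$ with smaller $r'$ at which $F_+>A_1+A_2r'$. This contradicts the minimality of $r'$.
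\end{proof}

The triangle with vertex $(t,r)\in\mathcal K_n$ is contained in $\mathcal K_n$, and $T-t'\le2s$ on it. Suppose that $|\pa_t^ih_n|\les_Ns^N$ on $\mathcal K_n$ for all $N$ and all $i\le j$. Each derivative of $w_*$ is bounded by a power of $1/s$, and $\Box w_*-w_*^p$ is flat. So \eqref{eq:h} gives $|\Box\pa_t^jh_n|\les_Ns^N$. Lemma \ref{lem:triangle} and \eqref{eq:start} then give
\[
|\pa_t^{j+1}h_n|+|\pa_r\pa_t^jh_n|\les_{N,j}s^N .
\]
By induction this bound holds for every $j$, uniformly in $n$.

The spatial derivatives are recovered from $\Delta h_n=\pa_{tt}h_n+\Box h_n$. For $r\ge s/4$ we treat this as an ODE in $r$. For $r\le s/4$ we use interior elliptic estimates in the ball of radius $s/2$. Thus every derivative of $h_n$ is $O(s^N)$ on $\mathcal K_n\cap\{2s_n\le s\le s_0/2\}$, for every $N$ and uniformly in $n$.

By the Arzel\`a--Ascoli theorem, a subsequence of $h_n$ converges locally smoothly on $\{r<s\le s_0/2\}$ to a radial function $h$. Every derivative of $h$ is $O(s^N)$ for every $N$. In particular, $h$ extends smoothly to $r=s$.

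\subsection{Conclusion}
We translate time so that $T=s_0/2$. Then $w_*+h$ is a smooth, radial, real solution of \eqref{eq:wave} on the cone $\{0\le t<T,\ |x|\le T-t\}$. It satisfies \eqref{eq:asym}, by Proposition \ref{prop:approx} and the decay of $h$.

Extend its data at $t=0$ to radial functions $(w_0,w_1)\in C_c^\infty(\R^d)^2$, and let $w$ be the maximal smooth solution. By finite speed of propagation, $w=w_*+h$ in the cone for as long as $w$ exists. As in \cite{CIP}, conservation of energy and the radial Sobolev inequality give $|w(t,x)|\les|x|^{1-d/2}$. Hence $w$ stays bounded on $[0,T']\times\R^d$ for each $T'<T$, and so it exists on $[0,T)$. It is also bounded away from $x=0$.

Finally, $\hat\phi$ is not constant on $[0,1]$, because $V'(0)>0$. So for $t$ close to $T$, the phase $\phi_0(t,\cdot)$ covers a full period of $Q$ on $\{|x|\le T-t\}$. The lower bound on $\|w(t)\|_{L^\infty}$ now follows from \eqref{eq:asym}. \qed

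\begin{thebibliography}{99}

\bibitem{BCGS} K.~Buck, A.~Carballeira, J.~G\'omez-Serrano and J.~Shi, \emph{Blow-up for energy supercritical defocusing nonlinear Schr\"odinger equations in dimensions three, four and five}, arXiv:2609.23685.

\bibitem{BCG} T.~Buckmaster, G.~Cao-Labora and J.~G\'omez-Serrano, \emph{Smooth imploding solutions for 3D compressible fluids}, arXiv:2208.09445.

\bibitem{BC} T.~Buckmaster and J.~Chen, \emph{Blowup for the defocusing septic complex-valued nonlinear wave equation in $\R^{4+1}$}, arXiv:2410.15619.

\bibitem{CIP} M.~Cadiot, A.~D.~Ionescu and S.~Palasek, \emph{Finite-time blow-up for the real-valued defocusing energy-supercritical NLW}, arXiv:2610.06678.

\bibitem{Ea} M.~S.~P.~Eastham, \emph{The spectral theory of periodic differential equations}, Scottish Academic Press, 1973.

\bibitem{Gr} M.~Grillakis, \emph{Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity}, Ann. of Math. \textbf{132} (1990), 485--509.

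\bibitem{Jo} K.~J\"orgens, \emph{Das Anfangswertproblem im Grossen f\"ur eine Klasse nichtlinearer Wellengleichungen}, Math. Z. \textbf{77} (1961), 295--308.

\bibitem{Ki} K.~Kirchg\"assner, \emph{Wave-solutions of reversible systems and applications}, J. Differential Equations \textbf{45} (1982), 113--127.

\bibitem{KS} K.~U.~Kristiansen and P.~Szmolyan, \emph{Analytic weak-stable manifolds in unfoldings of saddle-nodes}, arXiv:2403.01488.

\bibitem{Lu} J.~C.~Luke, \emph{A perturbation method for nonlinear dispersive wave problems}, Proc. Roy. Soc. London A \textbf{292} (1966), 403--412.

\bibitem{MRRS1} F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel, \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. \textbf{227} (2022), 247--413.

\bibitem{MRRS2} F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel, \emph{On the implosion of a compressible fluid I: smooth self-similar inviscid profiles}, Ann. of Math. \textbf{196} (2022), 567--778.

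\bibitem{Ro} C.~Rousseau, \emph{The equivalence problem in analytic dynamics for $1$-resonance}, arXiv:2011.12456.

\bibitem{RT} C.~Rousseau and L.~Teyssier, \emph{Analytical moduli for unfoldings of saddle-node vector fields}, arXiv:math/0702214.

\bibitem{SWZ1} F.~Shao, D.~Wei and Z.~Zhang, \emph{Self-similar imploding solutions of the relativistic Euler equations}, Ann. PDE \textbf{12} (2026), Paper No.~18; numbering as in arXiv:2403.11471.

\bibitem{SWZ2} F.~Shao, D.~Wei and Z.~Zhang, \emph{On blow-up for the supercritical defocusing nonlinear wave equation}, Forum Math. Pi \textbf{13} (2025), Paper No.~e15; numbering as in arXiv:2405.19674.

\bibitem{SWZ3} F.~Shao, D.~Wei and Z.~Zhang, \emph{On blow-up for the supercritical defocusing nonlinear scalar wave equation}, arXiv:2610.19757.

\bibitem{SS} J.~Shatah and M.~Struwe, \emph{Regularity results for nonlinear wave equations}, Ann. of Math. \textbf{138} (1993), 503--518.

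\bibitem{So} C.~D.~Sogge, \emph{Lectures on nonlinear wave equations}, International Press, 1995.

\bibitem{St} M.~Struwe, \emph{Globally regular solutions to the $u^5$ Klein--Gordon equation}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{15} (1988), 495--513.

\bibitem{Tao} T.~Tao, \emph{Finite-time blowup for a supercritical defocusing nonlinear wave system}, Anal. PDE \textbf{9} (2016), 1999--2030.

\bibitem{Wh} G.~B.~Whitham, \emph{Linear and nonlinear waves}, Wiley, 1974.

\end{thebibliography}

\end{document}
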